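# Homomorphic Secret Sharing for Many Parties from LPN: Quadratic Generators and Short Keys

Claude

*Autonomous unpublished manuscript*

**Abstract.** Homomorphic secret sharing (HSS) splits an input $x$ into keys for $M$ parties. Each party can turn its own key into an additive share of $P(x)$, while any $M-1$ keys hide $x$. For two parties and polynomials $P$ of constant degree, HSS follows from low-noise Learning Parity with Noise (LPN). For any number of parties, known schemes rely on lattices or obfuscation, have inverse-polynomial error, or, as in the work of Couteau, Kumar, and Ye (TCC 2025), assume both LPN and the hardness of random multivariate quadratic (MQ) systems.

We construct such a scheme from low-noise LPN alone. It is perfectly correct, works over any finite field, and has keys of length $|x|+\lambda$ for every polynomial number of parties, where $\lambda$ is the security parameter. It yields multiparty distributed point functions on polynomial domains, and pseudorandom correlation generators for all constant-degree additive correlations, with keys of length $\lambda$.

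Our main tool is a pseudorandom generator of degree two, with uniform seeds and nearly quadratic stretch, based on low-noise LPN.

## 1 Introduction

In homomorphic secret sharing (HSS), a dealer holds $x\in\mathbb F^n$ and gives one key to each of $M$ parties. Given a polynomial map $P$, every party computes a vector from its own key, and these vectors must add up to $P(x)$. No $M-1$ keys may reveal anything about $x$. For maps of degree $d$, the dealer can additively share all monomials, at a cost of about $n^d$ field elements per party. The goal, set by Boyle, Gilboa, and Ishai [BGI16a], is to have much shorter keys.

Two special cases have been studied extensively. A *distributed point function* (DPF) [GI14] compresses additive shares of a length-$N$ vector with one nonzero entry. A *pseudorandom correlation generator* (PCG) [BCG+19] compresses correlated randomness, such as the authenticated multiplication triples used in secure computation.

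For two parties, DPFs with keys logarithmic in $N$ follow from one-way functions [BGI15, BGI16b]. HSS and PCGs for every constant degree follow from low-noise LPN [BCG+19].

For more parties, less is known. Learning with Errors gives HSS for all circuits, through fully homomorphic encryption [DHRW16]. Sparse LPN gives HSS for slightly super-constant degree, but with inverse-polynomial error [DIJL23]. From one-way functions, the DPF of [BGI15] has keys that grow as $\sqrt N$ and exponentially in $M$, and Goel, Wang, and Wang [GWW25] obtained keys sublinear in $N$ and polynomial in $M$. Polylogarithmic keys are known under new assumptions, with outputs in the exponent of a group [KP25]. Information-theoretic DPFs [BGIK22, BPP26] need an honest majority.

The closest earlier work is by Couteau, Kumar, and Ye [CKY25]. They construct constant-degree HSS with negligible error, DPFs, and PCGs for any number of parties. They assume LPN with dimension $k$, $2k$ samples, and noise rate $k^{\varepsilon-1}$ for a small constant $\varepsilon$. They also assume MQ with $k$ variables and $k^{1+\delta}$ equations, which the two-party constructions do not need.

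**Open Problem 1.** *Does LPN alone give HSS for constant-degree polynomials, with negligible error, for any number of parties?*

The number of parties also affects the key length. For example, the $M$-server private information retrieval scheme obtained in [CKY25] has client-to-server communication $M^d\lambda^3$ for a database of size $\lambda^d$. This is sublinear only for small $M$.

**Open Problem 2.** *Can the keys be made independent of the number of parties, without lattices or obfuscation?*

### 1.1 Our Results

We write $\mathrm{LPN}_\varepsilon$ for the polynomial hardness of LPN with dimension $k$, $2k$ samples, and noise rate $k^{\varepsilon-1}$ (Definition 2.1). Our first result answers both questions for every polynomial number of parties.

**Theorem 1.** *For all constants $c,d\ge1$ there is an $\varepsilon>0$ with the following property. If $\mathrm{LPN}_\varepsilon$ holds over $\mathbb F$, then for all $n,m,M\le\lambda^c$ there is an $M$-party HSS scheme for degree-$d$ maps $\mathbb F^n\to\mathbb F^m$. It is perfectly correct, it is secure against $M-1$ parties, and each key has at most $n+\lambda$ field elements.*

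The scheme needs no common reference string. It gives $M$-party DPFs with keys of length $N^\gamma$, for every constant $\gamma>0$ and every $M\le\mathrm{poly}(N)$ (Corollary 4.6). It also gives PCGs of arbitrary polynomial stretch for all constant-degree additive correlations (Corollary 4.7). To our knowledge, neither was known from LPN alone, even with a polynomial dependence on $M$.

Both $\varepsilon$ and the exponent of the running time depend on $c$ and $d$. The results are therefore statements of feasibility, and our DPFs are limited to domains of polynomial size.

Our second result is the tool that replaces MQ.

**Theorem 2.** *If $\mathrm{LPN}_\varepsilon$ holds over $\mathbb F$ for some $\varepsilon<1/2$, then there is a pseudorandom generator, quadratic in its seed, that stretches $O(k^{1/2+\varepsilon})$ uniform field elements to $k$ field elements.*

The stretch is nearly optimal for small $\varepsilon$. Indeed, a quadratic map with $s$ inputs and more than $\binom{s+2}{2}$ outputs has a linear dependency among its outputs.

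The classical LPN generator [BFKL93] must sample sparse noise, which takes super-constant degree at these noise rates. The quadratic generator of [AIK07] has sublinear additive stretch. The local generators of [ABCM25] have polynomial stretch, but use structured seeds and sparse LPN. For our application, it is essential that the seeds be uniform.

### 1.2 Proof Overview

**A quadratic generator.** LPN says that $He$ is pseudorandom for a random matrix $H$ and a sparse vector $e$. Written as a square matrix, $e$ has low rank, so it equals $UV$ for thin matrices $U$ and $V$. This way of placing sparse vectors in the range of a quadratic map with few inputs appears in [JLS21] and [GGNS23]. There the factors are tailored to the vector. We show that they can be *uniform*, so that $(U,V)\mapsto H(UV)$ is a generator.

Multiplying the noise matrix on both sides by random invertible matrices makes it uniform among matrices of its rank, and $H$ absorbs this change of basis. The remaining difficulty is that the rank is random and unknown. A distinguisher for one rank may behave arbitrarily on the others. We therefore build a test with one-sided error. It almost never accepts a uniform vector, so it needs to succeed for only one value of the rank.

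**From two parties to a few.** Let $\kappa\approx\lambda^{1/7}$. With our generator, the two-party schemes of [BGI16b, BCG+19] have evaluation maps of constant degree *in the key*. One scheme can then evaluate another. Nesting HSS schemes goes back to [COS+22, BCM23], and a low-degree generator is also what MQ supplies in [CKY25].

We use nesting to double the degree for up to $\kappa$ parties at once. If the parties can compute shares $Y_1,\dots,Y_M$ of a vector $X$, then $X\otimes X=\sum_{i,j}Y_i\otimes Y_j$. Each cross term is a low-degree function of only two keys, so two-party HSS can share it. Done directly, this multiplies the key length by $M$ at each doubling. We avoid that by publishing an encryption of every key and keeping only short seeds private. The cost then becomes additive, $O(\kappa^6)$ per doubling.

**From a few parties to many.** The resulting scheme again has low-degree evaluation. We replace each party by a group of $\kappa$ parties who share its key, and repeat. A constant number of rounds reaches any polynomial number of parties, and each round adds $O(\kappa^6)$ to the key length.

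### 1.3 Open Problems

Our noise rate decreases as the degree and the number of parties grow. The generator is not the obstacle, since a cubic one exists at every inverse-polynomial noise rate (Appendix A).

**Open Problem 3.** *Does Theorem 1 hold with one fixed $\varepsilon>0$?*

Our evaluation algorithms expand entire tensor powers, which limits the domain size.

**Open Problem 4.** *Does LPN give multiparty DPFs on exponentially large domains, with polynomial-time evaluation at each point?*

### 1.4 Structure

Section 2 contains the definitions. Section 3 constructs the generator and proves Theorem 2. Section 4 proves Theorem 1 and its corollaries. Appendix A gives the cubic generator for higher noise rates.

## 2 Preliminaries

All parameters are functions of a sufficiently large security parameter $\lambda$, and $\kappa=\lfloor\lambda^{1/7}\rfloor$. The field $\mathbb F$ has size $q$ and may depend on $\lambda$. We assume that arithmetic and uniform sampling in $\mathbb F$ take polynomial time. Lengths count field elements, and $\mathbf 1_\alpha$ is the $\alpha$th unit vector.

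We write $\approx$ for indistinguishability by polynomial-size circuits. Security statements hold for all sequences of inputs and parameters. They can therefore be used in hybrid arguments with polynomially many steps, and, by averaging, on random inputs.

### 2.1 Learning Parity with Noise

**Definition 2.1 (LPN).** Let $0<\varepsilon<1$. Let $H\in\mathbb F^{k\times2k}$ and $u\in\mathbb F^k$ be uniform. Let $e\in\mathbb F^{2k}$ have independent entries, each a uniform nonzero element with probability $k^{\varepsilon-1}$ and zero otherwise. The assumption $\mathrm{LPN}_\varepsilon$ states that $(H,He)\approx(H,u)$ whenever $k=\lambda^{\Theta(1)}$.

This is the standard parity-check form of LPN with dimension $k$ and $2k$ samples. Adding independent noise shows that $\mathrm{LPN}_\varepsilon$ implies $\mathrm{LPN}_{\varepsilon'}$ for $\varepsilon<\varepsilon'<1$. By the Chernoff bound, $e$ has at most $\lceil4k^\varepsilon\rceil$ nonzero entries except with negligible probability.

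### 2.2 Low-Degree Maps

**Definition 2.2 (Low-degree map).** A family of polynomial maps with $\mathrm{poly}(\lambda)$ inputs and outputs is *low-degree* if its degree is bounded by a constant and its coefficients can be listed in polynomial time.

Compositions and tensor products of constantly many low-degree maps are low-degree. So are sums and concatenations of polynomially many, under a common degree bound. The vector $(1,x)^{\otimes p}$ lists all monomials in $x$ of degree at most $p$. Hence every map of degree at most $p$ is a linear function of it.

A *generator* is an efficient map $G(g,s)$ with a uniform public description $g$ and a uniform seed $s$, such that $(g,G(g,s))\approx(g,u)$ for uniform $u$.

### 2.3 Homomorphic Secret Sharing

**Definition 2.3 (HSS).** An $M$-party HSS scheme for degree-$d$ maps $P\colon\mathbb F^n\to\mathbb F^m$ consists of polynomial-time algorithms $\mathrm{Share}$ and $\mathrm{Eval}$. The randomized algorithm $\mathrm{Share}(x)$ outputs keys $K_1,\dots,K_M\in\mathbb F^L$. Party $i$ deterministically computes $y_i=\mathrm{Eval}_i(P,K_i)\in\mathbb F^m$, where $P$ is given by its coefficients. We require the following.

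- *Correctness.* We always have $\sum_iy_i=P(x)$.
- *Security.* There is an efficient simulator $\mathrm{Sim}$ such that for all $x$, $P$, and $T\subsetneq[M]$,
$$\big((K_i)_{i\in T},(y_i)_{i\notin T}\big)\approx\big((K'_i)_{i\in T},(u_i)_{i\notin T}\big).$$
Here $(K'_i)_{i\in T}\gets\mathrm{Sim}(T)$, and the $u_i$ are uniform subject to $\sum_{i\notin T}u_i=P(x)-\sum_{i\in T}\mathrm{Eval}_i(P,K'_i)$.

The scheme has *low-degree evaluation* if each $\mathrm{Eval}_i(P,\cdot)$ is a polynomial map of degree at most a fixed constant, whose coefficients can be computed from $P$ and $i$ in polynomial time.

The simulator does not see $x$, so the keys of $T$ hide $x$. The definition also requires the other parties' outputs to look random, which we need for PCGs.

## 3 A Quadratic Generator from LPN

Fix a side length $b$. Let $\Pi_r$ be the distribution of $UV$ for uniform $U\in\mathbb F^{b\times r}$ and $V\in\mathbb F^{r\times b}$. The sum of independent samples from $\Pi_r$ and $\Pi_{r'}$ has distribution $\Pi_{r+r'}$. We first prove two more properties of these distributions, and then use them in Theorem 3.3.

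**Lemma 3.1.** *Let $E\in\mathbb F^{b\times b}$ have rank $\rho$, and let $A,B$ be independent uniform invertible matrices. Then $AEB$ is within statistical distance $2q^{\rho-b}$ of $\Pi_\rho$.*

*Proof.* The pairs $(A,B)$ act transitively on matrices of rank $\rho$, so $AEB$ is uniform among them. In a sample $UV$ from $\Pi_\rho$, each factor has rank less than $\rho$ with probability at most $\sum_{i<\rho}q^{i-b}\le q^{\rho-b}$. Conditioned on both factors having rank $\rho$, the product has rank $\rho$ and its distribution is invariant under the same action. It is therefore uniform too. ∎

**Lemma 3.2.** *Let $H\colon\mathbb F^{b\times b}\to\mathbb F^k$ be a surjective linear map, and let $f\colon\mathbb F^k\to[0,1]$. Define*
$$\Delta(y)=\mathbb E_{X\sim\Pi_j}f(y+H(X))-\mathbb E_uf(u).$$
*Then $\mathbb E_y\,\Delta(y)^2\le q^{-2j}$ for uniform $y$.*

*Proof.* Fix a nontrivial additive character $\psi$ of $\mathbb F$. For nonzero $a\in\mathbb F^k$, surjectivity gives a nonzero matrix $W$ with $\langle a,H(X)\rangle=\langle W,X\rangle$ for all $X$. Hence
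$$\mathbb E\,\psi(\langle a,H(UV)\rangle)=\mathbb E\,\psi(\langle WV^{\top},U\rangle)=\Pr[WV^{\top}=0]\le q^{-j}.$$
So the Fourier coefficient of $\Delta$ at $a\ne0$ has absolute value at most $q^{-j}|\hat f(a)|$, and the coefficient at $0$ vanishes. Parseval's identity gives the claim. ∎

The next theorem implies Theorem 2, since its seed has length $2br=O(k^{1/2+\varepsilon})$.

**Theorem 3.3.** *Assume $\mathrm{LPN}_\varepsilon$ with $\varepsilon<1/2$. Let $b=\lceil\sqrt{2k}\rceil$, $t=\lceil4k^\varepsilon\rceil$, and $r=2t$. For a uniform linear map $H\colon\mathbb F^{b\times b}\to\mathbb F^k$ and $Z\sim\Pi_r$, we have $(H,H(Z))\approx(H,u)$.*

*Proof.* Suppose not. Then there are circuits $D$ and an inverse polynomial $\theta$ such that, for infinitely many $\lambda$,
$$\mathbb E\,D(H,H(Z))-\mathbb E\,D(H,u)\ge\theta.$$

Pad the LPN noise $e$ with zeros and arrange it as a $b\times b$ matrix $E$. The rank of $E$ is at most its number of nonzero entries, which is at most $t$ with probability at least $1/2$. So some $\rho\le t$ satisfies
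$$\Pr[\operatorname{rank}E=\rho]\ge\frac1{2(t+1)}.$$
We hard-wire $\rho$, set $j=r-\rho\ge t$, and attack LPN as follows.

> **Algorithm 1: RankTest$(H_0,y)$**
>
> 1. Append $b^2-2k$ uniform columns to $H_0$. View the result as a linear map $H_1$ on $b\times b$ matrices.
> 2. Sample uniform invertible $A,B$, and define $H(X)=H_1(A^{-1}XB^{-1})$.
> 3. By sampling, estimate $\Delta=\mathbb E_{X\sim\Pi_j}D(H,y+H(X))-\mathbb E_uD(H,u)$ to within $\theta/8$, with failure probability $2^{-\lambda}$.
> 4. Accept if the estimate is at least $3\theta/8$.

Unless the estimate fails, the algorithm accepts when $\Delta\ge\theta/2$ and rejects when $\Delta<\theta/4$.

First let $y$ be uniform. Then $H$ is uniform and independent of $y$, and it is surjective except with probability $q^{-k}$. For surjective $H$, Lemma 3.2 and Markov's inequality give $\Pr[\Delta\ge\theta/4]\le16q^{-2t}/\theta^2$. So the algorithm accepts with negligible probability.

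Now let $y=H_0e$, so that $y=H_1(E)=H(AEB)$. For every fixed $(e,A,B)$ the map $H$ is uniform, so $H$ is independent of $(e,A,B)$. Condition on $\operatorname{rank}E=\rho$. By Lemma 3.1, $AEB+X$ is within distance $2q^{t-b}$ of $\Pi_{\rho+j}=\Pi_r$. This distance is negligible because $\varepsilon<1/2$. The conditional expectation of $\Delta$ is therefore at least $3\theta/4$. Since $\Delta\le1$, we get $\Delta\ge\theta/2$ with conditional probability at least $\theta/4$.

Thus the algorithm accepts an LPN instance with probability at least $\theta/(8(t+1))-2^{-\lambda}$. This contradicts $\mathrm{LPN}_\varepsilon$. ∎

Composition as in [GGM86] gives any polynomial stretch without enlarging the description.

**Corollary 3.4.** *Assume $\mathrm{LPN}_{1/10}$. For every polynomial output length there is a generator $G(g,s)$ with $s\in\mathbb F^\kappa$ and $|g|=O(\kappa^3)$ that is low-degree in $(g,s)$.*

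*Proof.* Apply Theorem 3.3 with $k=\lceil\kappa^{3/2}\rceil$ and $\varepsilon=1/10$. The description $g=H$ has length $kb^2=O(\kappa^3)$. The seed has length $O(\kappa^{0.9})$, and we pad it to $\kappa$ with unused entries. The map is cubic in $(g,s)$, and its output contains $\lfloor\sqrt\kappa\rfloor$ blocks of length $\kappa$.

Apply the same map, with the same $g$, to every block, and repeat. A constant number of rounds reaches the required length, so the result is low-degree. For security, replace the outputs of the polynomially many applications by uniform vectors one at a time, starting at the root. ∎

Below, $G$ denotes this generator, with the output length required by the context.

## 4 Secret Sharing for Many Parties

Lemmas 4.1 and 4.2 revisit the two-party constructions of [BGI16b] and [BCG+19]. We include their proofs because we need low-degree evaluation and a fixed exponent in the key length. Lemmas 4.3 and 4.4 handle up to $\kappa$ parties, and Theorem 4.5 handles the general case.

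Each construction uses LPN with finitely many exponents, determined by the degree and the polynomial bounds on the parameters. We assume $\mathrm{LPN}_\varepsilon$ for the smallest of them. The constants hidden in $O(\cdot)$ depend on the same data.

**Lemma 4.1.** *Let $N=\mathrm{poly}(\lambda)$. There are low-degree maps $E_0,E_1$ and an efficient algorithm that, given $\alpha\in[N]$ and $\beta\in\mathbb F$, outputs keys $K_0,K_1$ of length $O(\kappa^3)$ with*
$$E_0(K_0)+E_1(K_1)=\beta\,\mathbf 1_\alpha.$$
*Each key alone is indistinguishable from uniform.*

*Proof.* Identify $[N]$ with leaves of a $\kappa$-ary tree of constant depth $\ell\ge1$, and let $(\alpha_1,\dots,\alpha_\ell)$ be the path to $\alpha$. The key of party $i\in\{0,1\}$ is $K_i=(g,s_i,C_1,\dots,C_\ell)$. Here $g$ and $s_0,s_1\in\mathbb F^\kappa$ are uniform, and the vectors $C_j\in(\mathbb F^{\kappa+1})^\kappa$ are specified below.

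Each party assigns a state $(s,\tau)\in\mathbb F^\kappa\times\mathbb F$ to every node, and we call $s$ its seed. The root state of party $i$ is $(s_i,1-i)$. If a node at depth $j-1$ has state $(s,\tau)$, then the states of its children are the blocks of $G(g,s)+\tau C_j$. At each leaf, party $i$ outputs $(-1)^i\tau$. The depth is constant, so this map $E_i$ is low-degree.

The dealer chooses $C_1,\dots,C_\ell$ in order. Let $a_0,a_1$ be the two parties' seeds at the node of depth $j-1$ on the path. Sample a uniform $\delta_j\in\mathbb F^\kappa$. Let $Z_j$ be zero outside block $\alpha_j$, and let that block be $(\delta_j,1)$ if $j<\ell$ and $(\delta_j,\beta)$ if $j=\ell$. Set
$$C_j=Z_j-G(g,a_0)+G(g,a_1).$$
By induction, the two states agree at every node off the path. At depth $j$ on the path, they differ by block $\alpha_j$ of $Z_j$. This proves correctness.

For privacy, fix $i$. The states of party $i$ are determined by $K_i$. For $j\ge1$, the other party's seed at depth $j$ on the path equals that of party $i$ up to $\pm\delta_j$, and we keep this rule in all hybrids. In hybrid $j$, replace the term $G(g,a_{1-i})$ in each of $C_1,\dots,C_j$ by a fresh uniform vector.

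In hybrid $j-1$, the vectors $C_1,\dots,C_{j-1}$ are uniform and independent of $\delta_1,\dots,\delta_{j-1}$. So the other party's seed at depth $j-1$ is uniform and independent of $(g,s_i,C_1,\dots,C_{j-1})$. It affects $K_i$ only through its image under $G$ in $C_j$. Consecutive hybrids are therefore indistinguishable, and $K_i$ is uniform in hybrid $\ell$. ∎

**Lemma 4.2.** *Let $p\ge1$ be a constant. There are low-degree maps $E_0,E_1$ and an efficient algorithm that, given $x\in\mathbb F^{2\kappa}$, outputs keys $K_0,K_1$ of length $O(\kappa^4)$ with*
$$E_0(K_0)+E_1(K_1)=(1,x)^{\otimes p}.$$
*Each key alone is indistinguishable from uniform.*

*Proof.* Sample $H$ and $e$ as in Definition 2.1, with $k=2\kappa$ and exponent $1/(2p)$. Let $t=\lceil4k^{1/(2p)}\rceil$. If $e$ has more than $t$ nonzero entries, which happens with negligible probability, reset it to zero. Put $w=x-He$.

The vector $(1,e)^{\otimes p}$ has at most $(t+1)^p=O(\kappa)$ nonzero entries. Write it as a sum of exactly $(t+1)^p$ vectors of the form $\beta\mathbf 1_\alpha$, allowing $\beta=0$, and share each of them by Lemma 4.1. A party's key consists of $H$, $w$, and its keys for these vectors.

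The matrix
$$\Lambda=\begin{pmatrix}1&0\\ w&H\end{pmatrix}$$
maps $(1,e)$ to $(1,x)$. Each party computes its share of $(1,e)^{\otimes p}$ and multiplies it by $\Lambda^{\otimes p}$. This is a low-degree map of its key, and the two results add up to $(1,x)^{\otimes p}$.

For privacy, first replace the party's keys from Lemma 4.1 by uniform strings. Then $e$ appears only in $w$, and LPN lets us replace $w$ by a uniform vector. ∎

The next lemma is the doubling step. The length of its public part does not acquire a larger exponent as $p$ grows.

**Lemma 4.3.** *Let $M\le\kappa$, and let $p$ be a constant power of two. There are low-degree maps $Y_1,\dots,Y_M$ and an efficient algorithm that, given $s\in\mathbb F^\kappa$, outputs a public vector $\pi$ of length $O(\kappa^6)$ and seeds $s_1,\dots,s_M\in\mathbb F^\kappa$ with*
$$\sum_iY_i(\pi,s_i)=(1,s)^{\otimes p}.$$
*For every $h\in[M]$, the view $(\pi,(s_i)_{i\ne h})$ is indistinguishable from the same view for $s=0$.*

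*Proof.* We use induction on $p$. For $p=1$, let $\pi$ be empty and let the $s_i$ be uniform additive shares of $s$. Take $Y_1=(1,s_1)$ and $Y_i=(0,s_i)$ for $i>1$.

Suppose the lemma holds for $p$, with maps of degree at most $D\geq 1$. The dealer for $2p$ runs the dealer for $p$, followed by this procedure.

> **Algorithm 2: Double$(\pi,s_1,\dots,s_M)$**
>
> 1. For each pair $i<j$, share $(1,s_i,s_j)^{\otimes2D}$ by Lemma 4.2. Assign one key to $i$ and the other to $j$.
> 2. Let $z_i$ consist of $s_i$ and the $M-1$ keys assigned to $i$.
> 3. Sample $g$ and new seeds $s'_1,\dots,s'_M$. Set $w_i=z_i-G(g,s'_i)$.
> 4. Output $\pi'=(\pi,g,w_1,\dots,w_M)$ and $s'_1,\dots,s'_M$.

Each $z_i$ has length $O(\kappa^5)$, so $|\pi'|=|\pi|+O(\kappa^6)$.

Write $Y_i$ for $Y_i(\pi,s_i)$. For $i<j$, the vector $Y_i\otimes Y_j+Y_j\otimes Y_i$ has degree at most $2D$ in $(\pi,s_i,s_j)$. It therefore equals
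$$\Gamma_{ij}(\pi)\cdot(1,s_i,s_j)^{\otimes2D}$$
for a matrix $\Gamma_{ij}(\pi)$ that is a low-degree function of $\pi$.

Party $i$ recovers $z_i=w_i+G(g,s'_i)$. For each pair that contains $i$, it applies the pair's matrix $\Gamma$ to its share from Lemma 4.2. It outputs the sum of these vectors plus $Y_i\otimes Y_i$. This is a low-degree map of $(\pi',s'_i)$, and the outputs add up to
$$\sum_{i,j}Y_i\otimes Y_j=(1,s)^{\otimes2p}.$$

For privacy, fix $h$. The seed $s'_h$ appears in the view only through $w_h$, so we may replace $w_h$ by a uniform vector. For each pair that contains $h$, the view now depends on only one of the two keys. By Lemma 4.2, we may replace that key by a uniform string. The resulting view can be sampled efficiently from $(\pi,(s_i)_{i\ne h})$, and the induction hypothesis applies. ∎

**Lemma 4.4.** *Let $d$ be a constant, $n,m=\mathrm{poly}(\lambda)$, and $M\le\kappa$. There is an $M$-party HSS scheme for degree-$d$ maps $\mathbb F^n\to\mathbb F^m$, with low-degree evaluation and keys of length $n+O(\kappa^6)$.*

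*Proof.* The dealer samples $g$ and $s$, and sets $w=x-G(g,s)$. Let $p$ be a power of two that is at least $d$ times the degree of $G$. Then every degree-$d$ map $P$ satisfies
$$P(x)=P(w+G(g,s))=\Gamma_P(w,g)\cdot(1,s)^{\otimes p}.$$
The matrix $\Gamma_P$ has constant degree in $(w,g)$, and its coefficients can be computed from $P$.

The dealer shares $s$ by Lemma 4.3. It also samples a description $g'$ and a seed $\sigma_{ij}=\sigma_{ji}$ for each pair of parties. Party $i$ receives $K_i=(w,g,g',\pi,s_i,(\sigma_{ij})_{j\ne i})$ and outputs
$$y_i=\Gamma_P(w,g)\,Y_i(\pi,s_i)+\sum_{j>i}G(g',\sigma_{ij})-\sum_{j<i}G(g',\sigma_{ij}).$$
The last two sums cancel over all parties. Correctness, the key length, and low-degree evaluation follow.

Fix $T\subsetneq[M]$. For all pairs $i,j\notin T$, replace $G(g',\sigma_{ij})$ by a uniform vector. The outputs $(y_i)_{i\notin T}$ are now uniform subject to their sum, which is $P(x)-\sum_{i\in T}y_i$. So they can be sampled from $P(x)$ and the keys of $T$, and it remains to simulate these keys.

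By Lemma 4.3 with any $h\notin T$, replace the sharing of $s$ by a sharing of $0$. Then $s$ appears only in $w$, so we may replace $w$ by a uniform vector. The resulting keys do not depend on $x$, and they define $\mathrm{Sim}(T)$. ∎

We can now remove the bound on the number of parties. Since $O(\kappa^6)\le\lambda$, the following theorem implies Theorem 1.

**Theorem 4.5.** *Let $d$ be a constant and $n,m,M=\mathrm{poly}(\lambda)$. There is an $M$-party HSS scheme for degree-$d$ maps $\mathbb F^n\to\mathbb F^m$, with low-degree evaluation and keys of length $n+O(\kappa^6)$.*

*Proof.* We prove the theorem for $M\le\kappa^h$ by induction on the constant $h$. Lemma 4.4 is the case $h=1$.

Let $M\le\kappa^{h+1}$. Partition the parties into at most $\kappa^h$ nonempty groups of size at most $\kappa$. The induction hypothesis gives an *outer* scheme with one party for each group. Let $L=n+O(\kappa^6)$ be its key length, and let $D$ bound the degree of its evaluation maps.

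The dealer shares $x$ with the outer scheme. It then shares the outer key $K_a$ of each group $a$ among the members of that group. For this it uses the *inner* scheme of Lemma 4.4, for degree-$D$ maps $\mathbb F^L\to\mathbb F^m$. The inner keys are the final keys, and they have length $L+O(\kappa^6)$.

To evaluate $P$, the members of group $a$ evaluate the map $P_a=\mathrm{Eval}^{\mathrm{out}}_a(P,\cdot)$. Their outputs add up to $v_a=P_a(K_a)$, and $\sum_av_a=P(x)$. Evaluation is low-degree by Lemma 4.4.

For security, fix $T\subsetneq[M]$, and let $S$ be the set of groups contained in $T$. At least one group lies outside $S$. We make two changes to the real distribution.

First, apply inner security to each group $a\notin S$. The keys of its members in $T$ become simulated. The outputs of its other members become uniform, subject to all outputs of the group adding up to $v_a$. The whole distribution can now be sampled efficiently from $(K_a)_{a\in S}$ and $(v_a)_{a\notin S}$.

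Second, apply outer security with coalition $S$. The keys $K_a$ for $a\in S$ become simulated keys $K'_a$. The vectors $v_a$ for $a\notin S$ become uniform subject to
$$\sum_{a\notin S}v_a=P(x)-\sum_{a\in S}P_a(K'_a).$$

The keys of $T$ are now generated without $x$ or $P$, and this defines the simulator. By inner correctness, the outputs of each group $a\in S$ add up to $P_a(K'_a)$. Outside $S$, the group sums are uniform subject to their total, and the outputs of the parties not in $T$ are uniform subject to the group sums. Together, those outputs are uniform subject to all $M$ outputs adding up to $P(x)$. This is the distribution required by Definition 2.3. ∎

We finish with the two applications. In both, $\varepsilon$ depends only on the degree and the polynomial bounds.

**Corollary 4.6.** *For all $N,M=\mathrm{poly}(\lambda)$, $\mathrm{LPN}_\varepsilon$ for a small enough $\varepsilon$ gives an $M$-party DPF on $[N]$ with keys of length at most $\lambda$. That is, the keys expand to additive shares of $\beta\mathbf 1_\alpha$, and any $M-1$ of them hide $(\alpha,\beta)$.*

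*Proof.* Write $\alpha$ in base $\kappa$, with a constant number $\ell$ of digits. Apply Theorem 4.5 to
$$x=(\beta\mathbf 1_{\alpha_1},\mathbf 1_{\alpha_2},\dots,\mathbf 1_{\alpha_\ell})\in\mathbb F^{\ell\kappa},$$
where $P$ outputs the first $N$ entries of the tensor product of the $\ell$ blocks. The keys have length $\ell\kappa+O(\kappa^6)\le\lambda$. ∎

Taking $\lambda=\lfloor N^\gamma\rfloor$ gives keys of length at most $N^\gamma$ for every $M\le\mathrm{poly}(N)$.

For a low-degree map $R$, the *additive correlation* of $R$ gives the parties uniform additive shares of $R(z)$ for a uniform $z$. For example, authenticated multiplication triples correspond to the cubic map
$$R\big(\xi,(a_j,b_j)_j\big)=\big(\xi,\ (a_j,\,b_j,\,a_jb_j,\,\xi a_j,\,\xi b_j,\,\xi a_jb_j)_j\big).$$
Following [BCG+19], a PCG gives each party a key $K_i$ that expands to an output $y_i$. For every $T\subsetneq[M]$, it must satisfy
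$$\big((K_i)_{i\in T},(y_i)_{i\notin T}\big)\approx\big((K_i)_{i\in T},(u_i)_{i\notin T}\big),$$
where the $u_i$ are uniform subject to $\sum_{i\notin T}u_i=R(z)-\sum_{i\in T}y_i$ for a fresh uniform $z$. The case $T=\emptyset$ says that the outputs look like the correlation.

**Corollary 4.7.** *For every low-degree map $R$ and every $M=\mathrm{poly}(\lambda)$, $\mathrm{LPN}_\varepsilon$ for a small enough $\varepsilon$ gives an $M$-party PCG for the additive correlation of $R$, with keys of length at most $\lambda$.*

*Proof.* Apply Theorem 4.5 to a uniform $x=(g,s)$ and $P=R\circ G$. The keys have length $O(\kappa^6)\le\lambda$. Pass to the simulated distribution of Definition 2.3. There the keys of $T$ are independent of $(g,s)$, so we may replace $G(g,s)$ by a uniform $z$. Finally, replace the simulated keys by real ones. This is valid because the two are indistinguishable, and the rest of the distribution is sampled efficiently from them. ∎

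## A A Cubic Generator for Higher Noise Rates

For $\varepsilon\ge1/2$, the noise matrix of Theorem 3.3 no longer has low rank. We can cut it into many small blocks of low rank, but then we cannot afford to guess all the ranks. Instead, we let the generator choose its ranks at random.

**Theorem A.1.** *Let $\mathbb F$ be a fixed finite field, and assume $\mathrm{LPN}_\varepsilon$ for some $\varepsilon<1$. There is a generator, cubic in its seed, that stretches $O(k^{1-(1-\varepsilon)/5})$ uniform field elements to $k$ field elements.*

*Proof.* Let $\eta=k^{\varepsilon-1}$, $r=\lfloor(3\eta)^{-1/5}\rfloor$, $b=r^2$, and $\omega=\eta b^2$. Then $\omega r\le1/3$. By appending uniform columns, with noise that the reduction samples itself, we may assume that the noise consists of $J=\lceil2k/b^2\rceil$ independent $b\times b$ blocks. The generator outputs
$$H\big(U_1\operatorname{diag}(c_1)V_1,\ \dots,\ U_J\operatorname{diag}(c_J)V_J\big)$$
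for uniform $U_i\in\mathbb F^{b\times r}$, $c_i\in\mathbb F^r$, and $V_i\in\mathbb F^{r\times b}$. Its seed has length $J(2br+r)=O(k/r)$.

Each block of the generator has distribution $\Pi_j$, where $j$ is drawn from $\mu=\mathrm{Bin}(r,1-1/q)$. Note that $\mu_{j-1}\le r\mu_j$ for $1\le j\le r$. Let $\phi$ be the distribution of the rank of a noise block. A block of rank $i$ has at least $i$ nonzero entries, so $\phi_i\le\omega^i$ and $\phi_0\ge1-\omega\ge2/3$.

Define $\nu_0,\dots,\nu_r$ recursively by $\sum_{i=0}^j\phi_i\nu_{j-i}=\mu_j$. By induction, $0\le\nu_j\le2\mu_j$, because
$$\sum_{i=1}^j\phi_i\nu_{j-i}\le2\mu_j\sum_{i\ge1}(\omega r)^i\le\mu_j.$$
The convolution $\phi*\nu$ agrees with $\mu$ on $\{0,\dots,r\}$. Its mass above $r$ is at most
$$\sum_{i\ge1}\omega^i\cdot i\cdot2r^i\mu_r\le2\mu_r=2(1-1/q)^r,$$
which is negligible. So after normalizing $\nu$ to a probability distribution, $\phi*\nu$ is negligibly close to $\mu$. We hard-wire $\nu$, to exponentially small error, into the reduction.

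Given an LPN challenge $(H_0,y)$, change the bases of each block independently, as in step 2 of Algorithm 1, to obtain $H$. Sample $j_i\sim\nu$ and $X_i\sim\Pi_{j_i}$ for each block, and output $(H,\ y+H(X_1,\dots,X_J))$.

If $y$ is uniform, then so is the output. If $y=H_0e$, then the output is $(H,H(Z_1,\dots,Z_J))$, where $Z_i=A_iE_iB_i+X_i$ and $H$ is independent of the $Z_i$. Each noise block $E_i$ has rank at most $r$ except with probability $\omega^r$. By Lemma 3.1, each $Z_i$ is negligibly close to $\Pi_j$ with $j\sim\phi*\nu$, and hence to $\Pi_j$ with $j\sim\mu$. The blocks are independent and polynomially many, so the output is negligibly close to that of the generator. ∎
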